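\documentclass[reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[A low frequency obstruction to elastic collisions]{A low frequency obstruction to elastic collisions of any number of solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For irrational $\al\in(1,2)$ we prove that an $L^2$ solution of
\[
\partial_tu=\partial_x(D^\al u-u^2)\quad\text{on }\R_t\times\R_x
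\]
which is asymptotic to a sum of solitons with distinct speeds, both as $t\to-\infty$ and as $t\to+\infty$, is a single soliton. For a fixed number of solitons only finitely many $\al\in(1,2)$ have to be excluded. The proof rests on an expansion of the radiation, to all orders, at zero frequency.
\end{abstract}
\subjclass[2020]{Primary: 35Q53; Secondary: 35C08, 35C20, 37K40}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

This paper is concerned with the interaction of solitons for the dispersion generalized Benjamin--Ono equation
\begin{equation}\label{eq}
\partial_tu=\partial_x(D^\al u-u^2)\quad\text{on }\R_t\times\R_x .
\end{equation}
Here $u$ is real-valued, $\al\in(1,2)$, and $D^\al$ has the symbol $|\xi|^\al$. The function $v=-2u(t,-x)$ solves $v_t+D^\al v_x+vv_x=0$. By the theorem of Herr, Ionescu, Kenig and Koch \cite{HIKK}, data in $H^\infty$ give global smooth solutions, and the solution map extends continuously from $L^2$ to $C([-T,T]:L^2)$ for every $T$. By a solution we mean an orbit of this $L^2$ flow. The flow conserves the mass $\int u^2$. For $s\geq\al/2$ it is also continuous in $H^s$ and conserves the energy $\int(\frac12|D^{\al/2}u|^2-\frac13u^3)$, see \cite{MV}.

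Let $Q$ denote the even, positive ground state of $D^\al Q+Q=Q^2$, which is unique by \cite{FL}, and let $Q_c(x)=cQ(c^{1/\al}x)$. The solitons are the solutions $Q_c(x-ct-y)$, $c>0$, $y\in\R$. We call a solution $u$ an {\it outgoing $N$-soliton}, $N\geq1$, with speeds $0<c_1<\dots<c_N$ if there are functions $x_j(t)=c_jt+o(|t|)$ such that
\begin{equation}\label{def}
\Big\|u(t)-\sum_{j=1}^NQ_{c_j}(\cdot-x_j(t))\Big\|_{L^2}\to0
\end{equation}
as $t\to+\infty$. We call it an {\it incoming $N$-soliton} if this holds as $t\to-\infty$. The symmetry $u\mapsto u(-t,-x)$ exchanges the two notions. Such solutions exist for all speeds \cite{Ey}. A collision is elastic if an incoming multi-soliton is also an outgoing one, possibly with a different number of solitons and different speeds. Our main theorem excludes this.

\begin{theorem}\label{main}
(a) Assume $\al\in(1,2)$ is irrational. If a solution of \eqref{eq} is an incoming $N$-soliton and an outgoing $N'$-soliton, then $N=N'=1$ and the solution is a soliton.

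(b) For every $N\geq2$ there is an integer $q_N$ with the following property. If $\al\in(1,2)$ is not a fraction with denominator at most $q_N$, then no incoming $N$-soliton is an outgoing $N'$-soliton, for any $N'$.
\end{theorem}

There is no restriction on the distinct speeds or on the positions, and no rate is assumed in \eqref{def}. The conclusion is false at both ends of the range, since the KdV equation ($\al=2$) and the Benjamin--Ono equation ($\al=1$) have explicit elastic $N$-solitons \cite{Hi,Mat}. The proof does not cover fractions whose denominator is small in terms of $N$, or asymptotic states with repeated speeds. It does not estimate the size of the radiation.

The Cauchy problem for \eqref{eq} is well developed, see \cite{HIKK,MV,AL}, but much less is known about its dynamics. Eychenne \cite{Ey} constructed outgoing multi-solitons, as a first step towards the collision problem. Rigorous results on inelasticity go back to the work of Martel and Merle on the quartic KdV equation. They treated two solitons with very different speeds \cite{MM1} and with nearly equal speeds \cite{MM2}, and $N$ solitons under the condition $\sum_j(1-c_j/c_N)^2\leq1/16$ \cite{MM3}. See \cite{Mu} for other nonlinearities. Liu and Yang \cite{LY} recently settled the case of two quartic solitons with arbitrary speeds. For the energy critical wave equation in five dimensions, where the solitons decay algebraically, inelasticity was proved in \cite{MM4}. As in \cite{MM3,MM4}, we never describe the collision itself, but compare the spatial tails dictated by the two ends of the time axis.

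The difficulty with a general $N$ is that the outgoing speeds and positions are unknown. Any fixed number of identities can be satisfied by adjusting them. We obtain arbitrarily many identities from the singularity of the symbol at $\xi=0$. If no radiation is present at either end, then the space-time Fourier transform of $u^2$ vanishes, in a suitable sense, on the dispersion curve. We expand this relation as $\xi\to0$ in the monomials $\xi^m|\xi|^{n\al}$. For irrational $\al$ the quantity $z=|\xi|^\al$ behaves as a variable independent of $\xi$, and the terms with $m=0$ and $m=1$ can be summed explicitly in $z$. The first sum shows that the speeds are conserved. The second contains the unknown shifts of the solitons, and the effect of the tail of each soliton on the position and mass of the others. It also contains the overlap of two tails. This last term has a monodromy in $z$ which nothing else can cancel.

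The argument needs complete asymptotic expansions of multi-solitons. We use the elementary part of Melrose's calculus of polyhomogeneous functions \cite{Me,Gr}, which has been applied to multi-solitons of wave equations in \cite{Ka}. The energy estimates adapt the uniqueness proof of Martel \cite{Ma}, with commutator bounds in the spirit of \cite{KMR,Ey}. The tail of $Q$ was studied in \cite{EV}, and the effect of the point $\xi=0$ on the decay of solutions in \cite{FLP}.

In section \ref{red} we deduce Theorem \ref{main} from two low frequency identities, Proposition \ref{ident}. In section \ref{energyspace} we show that \eqref{def} improves to convergence in the energy space. In section \ref{spaces} we define our function spaces. We then construct approximate solutions (section \ref{approx}), prove a stability estimate (section \ref{energy}), and determine the structure of multi-solitons (section \ref{structure}). Proposition \ref{ident} is proved in section \ref{last}.

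\section{Reduction to low frequency identities}\label{red}

Let $M(c)=\int Q_c^2=c^\gamma M(1)$, where $\gamma=2-1/\al$. Let $L_c=D^\al+c-2Q_c$ and $\Lambda=\partial_c$. Given speeds $c_j$, we write $Q_j$, $L_j$, $M_j$, $M_j'$ for $Q_{c_j}$, $L_{c_j}$, $M(c_j)$, $M'(c_j)$. By \cite{FL}, $Q\in H^\infty$ and $Q(x)\lesssim\la x\ra^{-1-\al}$. Moreover $L_c$ has exactly one negative eigenvalue, and its kernel is spanned by $Q_c'$. Since $M'(c)>0$, the argument of \cite{We} gives
\begin{equation}\label{coer}
\|f\|_{H^{\al/2}}^2\leq C\la L_cf,f\ra+C'\big(\la f,Q_c\ra^2+\la f,Q_c'\ra^2\big).
\end{equation}

For $z$ near $0$ and $i\neq j$ we define
\[
P_{ij}(z)=\big[c_i+|c_i-c_j|^{-\al}z(c_j+z)^\al\big]^{-1},
\]
\begin{equation}\label{Theta}
\Theta(z)=\sum_{i\neq j}\frac{M_iM_j}{|c_i-c_j|}\Big[P_{ij}P_{ji}-\frac{2P_{ij}}{c_j-c_i}
-\frac{2(P_{ij}-1/c_i)}{c_j+z}\Big(1-\frac{c_j}{\gamma(c_j-c_i)}\Big)\Big].
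\end{equation}
Let $q$ be the denominator of $\al$ in lowest terms, with $q=\infty$ if $\al$ is irrational.

\begin{proposition}\label{ident}
Assume $u$ is an incoming multi-soliton with speeds $c_j^-$ and an outgoing multi-soliton with speeds $c_j^+$.

(a) As $z\to0$,
\[
\sum_j\frac{M(c_j^+)}{c_j^++z}-\sum_j\frac{M(c_j^-)}{c_j^-+z}=O(z^q).
\]

(b) If both families of speeds equal $c_1,\dots,c_N$, then there are constants $\lambda_0,\dots,\lambda_N$ such that
\begin{equation}\label{G}
\mathcal G(z):=\Theta(z)-\lambda_0-\sum_{j=1}^N\frac{\lambda_j}{c_j+z}=O(z^q).
\end{equation}

(c) If there is only one outgoing speed, then $u$ is a soliton.
\end{proposition}

The second identity is incompatible with the branching of $\Theta$.

\begin{lemma}\label{alg}
Assume $N\geq2$. Let $d_N=N^N(N^2+1)$ and $q_N=3Nd_N^2$. For any $\al\in(1,2)$, any distinct positive speeds and any $\lambda_0,\dots,\lambda_N$, the function $\mathcal G$ vanishes at $0$ to order at most $q_N$.
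\end{lemma}

\begin{proof}
Let $w_j=(c_j+z)^\al$ and $\Pi=\prod_j(c_j+z)$. Then $\widetilde{\mathcal G}=\mathcal G\cdot\Pi\prod_{i\neq j}P_{ij}^{-1}$ is a polynomial in $(z,w_1,\dots,w_N)$. Its degree is at most $N^2$ in $z$ and at most $N-1$ in each $w_j$.

Assume $\mathcal G\equiv0$. Continuing $\widetilde{\mathcal G}$ around the point $-c_j$, we see that the identity persists when $w_j$ is replaced by $e^{2\pi\sqrt{-1}\,\al}w_j\neq w_j$. We take the second difference of $\mathcal G$ with respect to these substitutions for $j=1$ and $j=2$. Since $P_{ij}$ depends only on $z$ and $w_j$, only the product $P_{12}P_{21}$ contributes. We obtain $(P_{12}^*-P_{12})(P_{21}^*-P_{21})\equiv0$, where the star denotes the continued function. Neither factor vanishes identically, so $\mathcal G\not\equiv0$.

Consider the space of analytic germs spanned by the monomials $z^m\prod_jw_j^{e_j}$ with $m\leq N^2$ and $e_j\leq N-1$. Its dimension is $d\leq d_N$, and we choose a basis of monomials. The $l$-th derivative of such a monomial is $\Pi^{-l}\prod_jw_j^{e_j}$ times a polynomial in $z$ of degree at most $N^2+lN$. The Wronskian of the basis is not identically zero, so it vanishes at $0$ to order at most $dN^2+Nd^2/2$. Up to a nonzero factor, this is also the Wronskian of a basis containing $\widetilde{\mathcal G}$. Thus $\widetilde{\mathcal G}$, and hence $\mathcal G$, vanishes to order at most $d+dN^2+Nd^2/2\leq q_N$.
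\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume there are $N\geq2$ incoming speeds and $q>q_N$. By Proposition \ref{ident} (a), the positive measures $\sum_jM(c_j^\pm)(c_j^\pm)^{-1}\delta_{1/c_j^\pm}$ have the same moments up to order $2N$. Integrating the polynomial $\prod_j(s-1/c_j^-)^2$, we find that every outgoing speed is an incoming speed. Integrating $\prod_{j\neq i}(s-1/c_j^-)$, we find that $c_i^-$ is an outgoing speed. Thus \eqref{G} holds, which contradicts Lemma \ref{alg}. This proves part (b). Part (a) follows from part (b), the symmetry $u\mapsto u(-t,-x)$, and Proposition \ref{ident} (c).
\end{proof}

It remains to prove Proposition \ref{ident}. From now on $\al\in(1,2)$ is arbitrary, $\omega(\xi)=\xi|\xi|^\al$, and $\widehat f(\xi)=\int e^{-ix\xi}f\,dx$.

\section{Convergence in the energy space}\label{energyspace}

We begin with some commutator bounds.

\begin{lemma}\label{comm}
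Assume $h(x)=h_0((x-x_0)/\ell)$, where $\ell\geq1$ and $h_0'\in C_0^\infty$. Let $Bf=\partial_x[D^\al,h]f-\al h'D^\al f$. Then
\begin{gather}
\|[D^{\al/2},h]f\|_{L^2}\lesssim\ell^{-\al/2}\|f\|_{L^2},\label{c1}\\
\big|\la h^2f,D^\al f\ra-\|D^{\al/2}(hf)\|_{L^2}^2\big|\lesssim\ell^{-\al}\|f\|_{L^2}^2,\label{c2}\\
\big|2\la hf,\partial_xD^\al f\ra+(1+\al)\la h'f,D^\al f\ra\big|\lesssim\ell^{-1-\al}\|f\|_{L^2}^2,\label{c3}\\
\|Bf\|_{L^2}\lesssim\ell^{-2}\|f\|_{H^{\al/2}},\qquad|\la Bf,D^\al f\ra|\lesssim\ell^{-2}\|f\|_{H^{\al/2}}^2.\label{c4}
\end{gather}
\end{lemma}

\begin{proof}
The form in \eqref{c2} has the kernel $C(h(x)-h(x'))^2|x-x'|^{-1-\al}$, and Schur's test applies. The other expressions have Fourier kernels $\widehat{h'}(\zeta)m(\xi,\eta)$, with $\zeta=\xi-\eta$, and $\int|\zeta|^s|\widehat{h'}|\,d\zeta\lesssim\ell^{-1-s}$ for $s>-1$. In \eqref{c1}, $|m|\leq|\zeta|^{\al/2-1}$. In the remaining cases $m$ is homogeneous, smooth near the diagonal away from the origin, and zero on the diagonal. For the two quadratic forms we may symmetrize $m$, and it then vanishes to second order. With $\varrho=|\xi|+|\eta|$, this gives $|m|\lesssim\zeta^2\varrho^{\al-2}\leq|\zeta|^\al$ in \eqref{c3}. In \eqref{c4} it gives $|m|\lesssim|\zeta|\varrho^{\al-1}$ and $|m|\lesssim\zeta^2\varrho^{2\al-2}$ respectively. These bounds suffice, since $\al-1\leq\al/2$.
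\end{proof}

\begin{proposition}\label{upgrade}
Assume $u$ is both an incoming and an outgoing multi-soliton. Then $u\in C(\R:H^{\al/2})$, and \eqref{def} holds in $H^{\al/2}$ at both ends.
\end{proposition}

\begin{proof}
Let $h$ be as in Lemma \ref{comm}, with $x_0$ and $\ell$ depending on $t$. For smooth solutions \eqref{c3} gives
\begin{equation}\label{kato0}
\frac d{dt}\int hu^2=\int h_tu^2-(1+\al)\la h_xu,D^\al u\ra+\frac43\int h_xu^3+O(\ell^{-1-\al}\|u\|_{L^2}^2).
\end{equation}
Assume $h_0'$ is the square of a $C_0^\infty$ function. Write $h_x=\varphi^2$, and let $m(t)$ be the $L^2$ norm of $u(t)$ on the support of $\varphi$. We use \eqref{c2}, the bound $\int\varphi^2|u|^3\leq m\|\varphi u\|_{L^4}^2$, and the Gagliardo--Nirenberg inequality. With $p=2\al/(2\al-1)$ we obtain
\begin{equation}\label{kato}
\frac d{dt}\int hu^2\leq\int(h_t+C_0m^ph_x)u^2-\|D^{\al/2}(\varphi u)\|_{L^2}^2+C\ell^{-1-\al}\|u\|_{L^2}^2.
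\end{equation}
By approximation, the integrated form of \eqref{kato} holds for all $L^2$ solutions.

{\bf Step 1: spatial decay.} Let $h_0=-1$ on $(-\infty,-1]$ and $h_0=0$ on $[0,\infty)$. Let $\delta=c_1/4$, where $c_1$ is the least outgoing speed. For $R\geq0$ take $x_0=2\delta t-R$ and $\ell=R+\delta t$. Then $h_t\leq-\delta h_x$, and $h$ is supported in $\{x\leq c_1t/2\}$. The mass of $u$ in this region tends to $0$. Integrating \eqref{kato} over $[t,\infty)$, we get
\begin{equation}\label{left}
\int_{x\leq\delta t-2R}u^2(t)\,dx\lesssim(R+t)^{-\al}\qquad\text{for }t\geq T_0,
\end{equation}
with $T_0$ independent of $R$. Next take $\ell=R\geq1$ and $x_0=C_0\|u\|_{L^2}^p\,t-R$, and integrate \eqref{kato} over $[t,T_0]$. It follows that $\int_{x<-R}u^2(t)\lesssim R^{-\al}$, locally uniformly in $t\in\R$. The incoming end gives the same bound for $x>R$. Since $\al>1$, the integral $\int|x|u^2$ is locally bounded in time.

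{\bf Step 2: the virial identity.} Take $h=h_0(x/R)$ with $h_0(0)=0$ and $h_0'=1$ near $0$. We multiply \eqref{kato} by $R$ and let $R\to\infty$. This shows that $u(t)\in H^{\al/2}$ for almost every $t$. Hence $u\in C(\R:H^{\al/2})$, and $u$ is bounded in this space by the conservation laws. The same limit in \eqref{kato0} gives
\[
\frac d{dt}\int xu^2=-(1+\al)\|D^{\al/2}u\|_{L^2}^2+\frac43\int u^3.
\]
For a soliton the right-hand side equals $cM(c)$. Let $\ep(t)$ be the difference in \eqref{def}. As $t\to+\infty$ it tends to $0$ in $L^2\cap L^3$. By conservation of energy, $\|D^{\al/2}\ep\|_{L^2}^2$ has a limit $e\geq0$, and
\[
t^{-1}\int xu^2\to\sum_jc_jM_j-(1+\al)e.
\]
On the other hand, \eqref{left} gives $\int_{x<0}|x|u^2\lesssim t^{1-\al}$. Together with \eqref{def}, this shows that the limit is at least $\sum_jc_jM_j$. Thus $e=0$. The other end follows by symmetry.
\end{proof}

\section{Spaces of polyhomogeneous functions}\label{spaces}

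An {\it index set} is a subset $\Sigma\subset\R$ which is bounded below, has no finite accumulation point, and satisfies $\Sigma+1\subset\Sigma$. With $\Z_+=\{0,1,\dots\}$, our main examples are
\[
\Gamma_k=\{m+n\al:\ m,n\in\Z,\ m\geq k,\ n\geq1\},\qquad\Gamma_*=\Z_+\cup\Gamma_0 .
\]
Notice that $\Gamma_k+\Gamma_l\subset\Gamma_{k+l}$ and $\Gamma_*+\Gamma_k=\Gamma_k$.

Let $F(\rho_1,\dots,\rho_n;w)$ be smooth, where the $\rho_i$ range over bounded intervals $(0,\rho_0]$ and $w$ over a compact box. We say that $F$ is {\it polyhomogeneous with index sets} $\Sigma_1,\dots,\Sigma_n$ if, for every $K$, it is a finite sum of terms
\begin{equation}\label{phg}
\prod_{i\in A}\rho_i^{\sigma_i}(\log\rho_i)^{l_i}\cdot G\big((\rho_i)_{i\notin A};w\big),\qquad A\subset\{1,\dots,n\},\ \sigma_i\in\Sigma_i,\ l_i\in\Z_+ .
\end{equation}
Here $G$ and its derivatives of order at most $K$ with respect to $\rho_i\partial_{\rho_i}$ and $\partial_w$ are $O(\prod_{i\notin A}\rho_i^K)$.

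We use the following standard rules, see \cite{Me,Gr}. Under multiplication the index sets add. One may substitute for $\rho_i$ a monomial in new variables, times a smooth positive function. One may substitute for $w$ a polyhomogeneous function with positive exponents, and expand by Taylor's formula. Finally,
\begin{equation}\label{push}
\int_\rho^1F(a,\rho/a,\dots)\,\frac{da}a\quad\text{ has the index set }\Sigma_1\cup\Sigma_2\text{ in }\rho,
\end{equation}
and the other index sets are unchanged. Indeed, for a term \eqref{phg} with $1,2\in A$ the integral is elementary. If exactly one of the two indices belongs to $A$, we extend the integral to $0$ in the other variable, which costs $O(\rho^{K-1})$. If neither does, the integral is $O(\rho^{K-1})$.

\subsection{Functions of one variable}
For an index set $\Xi\subset(1,\infty)$ let $\cS(\Xi)$ be the space of smooth functions on $\R$ which are polyhomogeneous in $1/|x|$ at $\pm\infty$ with index set $\Xi$. The formulas for Fourier transforms of homogeneous distributions \cite[Sections 3.2 and 7.1]{Ho}, differentiated with respect to the degree, give the following description.
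\begin{itemize}
\item[(F)] We have $g\in\cS(\Xi)$ if and only if $\widehat g$ is smooth away from $0$, rapidly decreasing with all derivatives, and near $0$ is the sum of a smooth function and a function which on each side is polyhomogeneous in $|\xi|$ with index set $\Xi-1$.
\end{itemize}
Let $\cS^{k,m}(\Xi)$ consist of the sums of a function $r$ with $\la x\ra^kr\in H^m$ and finitely many terms $x_\pm^{-\sigma}\log^l|x|$, cut off near $0$, with $\sigma\in\Xi$ and $\sigma\leq k+1/2$. We fix a bound for $l$, which may increase from line to line, and take the direct sum norm. Then $\cS(\Xi)=\bigcap_{k,m}\cS^{k,m}(\Xi)$.

\begin{lemma}\label{oneD}
Assume $\Gamma_1\subset\Xi\subset(1,\infty)$ and $\Xi+\al\subset\Xi$.

(a) The operators $\partial_x$, $D^\al$, $(c+D^\al)^{-1}$ and $e^{\tau\partial_xD^\al}$ are bounded from $\cS^{k,m+C}(\Xi)$ to $\cS^{k,m}(\Xi)$, with $C=C(k)$. The norm of the last one is $O(\la\tau\ra^C)$.

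(b) We have $Q\in\cS(\Gamma_1)$. If $g\in\cS(\Xi)$ and $\la g,Q_c'\ra=0$, then $L_cv=g$ has a solution $v\in\cS(\Xi)$.
\end{lemma}

\begin{proof}
Each symbol $\mathfrak m$ is a smooth function of $(\xi,|\xi|^\al)$. For the explicit terms and for Schwartz functions we use (F), Taylor's formula and $\Gamma_0\subset\Xi-1$. After subtracting a Schwartz function from $r$, we may assume that $\widehat r$ and its first $k-1$ derivatives vanish at $0$. Then $|\xi|^{-j}\widehat r^{\,(k-j)}\in L^2$ for $j\leq k$, by Hardy's inequality. Since $|\mathfrak m^{(j)}|\lesssim|\xi|^{-j}$ near $0$, part (a) follows from the Leibniz rule. The dependence on $\tau$ is polynomial at each step.

For (b) we observe that
\begin{equation}\label{prod}
\cS^{k,m}(\Gamma_1)\cdot\cS^{k,m}(\Xi)\subset\cS^{k+1,m}(\Xi),\qquad k,m\geq1 .
\end{equation}
Since $\la x\ra Q\in L^2$ and $Q\in H^\infty$, interpolation gives $\la x\ra^{1/2}Q\in H^\infty$. Hence $Q^2\in\cS^{1,m}(\Gamma_1)$ for all $m$. The identity $Q=(1+D^\al)^{-1}Q^2$, part (a) and \eqref{prod} show by induction on $k$ that $Q\in\cS(\Gamma_1)$. The same induction applies to a solution $v\in H^\infty$, written as $v=(c+D^\al)^{-1}(g+2Q_cv)$.
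\end{proof}

\subsection{Functions on the half-plane}
We fix speeds $0<c_1<\dots<c_N$, and $\delta_0>0$ so small that the intervals $[c_j-4\delta_0,c_j+4\delta_0]$ are disjoint and contained in $(0,\infty)$. Let $\chi_j$ be a smooth function of $v=x/t$, equal to $1$ for $|v-c_j|\leq\delta_0$ and to $0$ for $|v-c_j|\geq2\delta_0$. Near the $j$-th ray we write $y=x-c_jt$.

We define $\cP(\Sigma,\Sigma',\Sigma'')$ as the space of smooth functions on $\{t\geq1\}$ which are polyhomogeneous in each of the following regions:
\[
\begin{array}{lll}
\text{region}&\text{variables}&\text{index sets}\\[2pt]
y\text{ bounded}&(1/t;\ y)&\Sigma\\
1\leq|y|\leq4\delta_0t&(|y|/t,\ 1/|y|)&\Sigma,\ \Sigma'\\
v\text{ in a compact subset of }\R\setminus\{c_1,\dots,c_N\}\quad&(1/t;\ v)&\Sigma'\\
|x|\geq2c_Nt&(1/t,\ t/|x|)&\Sigma',\ \Sigma''.
\end{array}
\]
We call $\Sigma$, $\Sigma'$, $\Sigma''$ the inner, outer and tail index sets, and abbreviate $\cP(k,l,m)=\cP(\Gamma_k,\Gamma_l,\Gamma_m)$. Both $\partial_t$ and $\partial_x$ add $1$ to the outer index set, and $\partial_x$ also adds $1$ to the tail index set. A function of $t$ alone, with index set $\Sigma$ in $1/t$, lies in $\cP(\Sigma,\Sigma,\Z_+)$. If $g\in\cS(\Gamma_k)$, then $g(x-c_jt)\in\cP(\Z_+\cup\Gamma_k,\Gamma_k,\Gamma_k)$, and along the other rays its inner index set is $\Gamma_k$. Let
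\[
If(t,x)=\int_t^\infty f(s,x)\,ds .
\]

\begin{lemma}\label{calc}
Assume $\Sigma,\Phi\subset(1,\infty)$ are index sets and $\Sigma+\al\subset\Sigma$.

(a) If $f\in\cP(\Sigma,\Sigma+1,\Phi)$, then $If\in\cP(\Sigma,\Sigma,\Sigma\cup\Phi)$, and $\int f\,dx$ has the index set $\Sigma$ in $1/t$.

(b) If $f\in\cP(\Sigma,\Sigma,\Gamma_1)$, then $D^\al f\in\cP(\Sigma,\Sigma+\al,\Gamma_1)$.
\end{lemma}

\begin{proof}
The part of $f$ with bounded $t$ is handled by Lemma \ref{oneD}, so we assume $f=0$ for $t\leq2$. Using the cutoffs $\chi_j$, it suffices to consider two cases.

{\bf Case 1: $f$ vanishes for $v$ near every $c_j$.} For (a) write $tf=F(1/t,v)$, where $F$ has the index set $\Sigma$ in the first variable. Then $\int f\,dx=\int F\,dv$. For bounded $v$ we have $If=\int_0^1F(a/t,av)\,da/a$. This has the index set $\Sigma$ in $1/t$ and is smooth in $v$, also across the rays. For $|x|\geq t$ write $tf=\widetilde F(1/t,t/|x|)$. Then
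\[
If(t,x)=If(|x|,x)+\int_{t/|x|}^1\widetilde F\Big(\frac at,\frac t{a|x|}\Big)\frac{da}a,
\]
and \eqref{push} applies. For (b) we use $D_x^\al=t^{-\al}D_v^\al$ and apply Lemma \ref{oneD} (a), in the variable $v$, to each term of the expansion.

{\bf Case 2: $f$ is supported in $|y|\leq2\delta_0t$.} For (a) we use $(x,y)$ as coordinates. Since $x/t=c_j+y/t$, we may replace $t$ by $x$ in the first two regions. At fixed $x$ we have $c_jIf=\int_{-\infty}^yf\,dy'$. For $y\geq1$ write $yf=F(y/x,1/y)$, with index sets $\Sigma,\Sigma$. Then
\[
\int_1^yf\,dy'=\int_{1/y}^1F\Big(\frac yx\cdot\frac1{ay},a\Big)\frac{da}a
\]
has the index sets $\Sigma,\Sigma$ by \eqref{push}. Negative $y$ are treated in the same way, and the range $|y'|\leq1$ is immediate. Evaluating at the edges of the cone, we see that $\int_{-\infty}^0f\,dy'$ and $\int_0^\infty f\,dy'$ have the index set $\Sigma$ in $1/x$. This gives the claim for $If$, since $If$ vanishes to the left of the cone and depends only on $x$ to its right. The same computation at fixed $t$ gives the claim for $\int f\,dx$.

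For (b) we use the coordinates $(t,y)$ and the off-diagonal kernel $C|y-y'|^{-1-\al}$ of $D^\al$. For $1\leq|y|\leq4\delta_0t$,
\[
|y|^\al D^\al f(y)=\ell\big[f(t,y\,\cdot)\big]+\int k(y'/y)f(t,y')\frac{dy'}{|y'|}.
\]
Here $\ell$ is a fixed distribution supported near $1$, and $k(s)$ is $C|s||1-s|^{-1-\al}$ with a neighborhood of $s=1$ smoothly removed. We claim that the right-hand side has the index sets $\Sigma,\Sigma$. This is clear for the first term and for the range $|y'|\leq1$. Write $f=F_\pm(|y'|/t,1/|y'|)$ for $\pm y'\geq1$. The other two ranges give the integrands
\begin{align*}
&k(\pm b)\,F_\pm(b|y|/t,a),&&a=1/|y'|,\quad b=|y'/y|,&&\text{if }1\leq|y'|\leq|y|,\\
&k(\pm1/a)\,F_\pm(b,a/|y|),&&a=|y/y'|,\quad b=|y'|/t,&&\text{if }|y'|\geq|y|.
\end{align*}
Both have the index set $\Sigma$ in $a$ and in $b$, so \eqref{push} proves the claim. For bounded $y$ the range of large $y'$ is treated in the same way. Finally, for $|y|\geq3\delta_0t$,
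\[
D^\al f=C|y|^{-1-\al}\int\Big(1-\frac ty\cdot\frac{y'}t\Big)^{-1-\al}f(t,y')\,dy'.
\]
The integral is smooth in $t/y$ and, by the computation in (a), has the index set $\Sigma-1$ in $1/t$. This gives the outer index set $\Sigma+\al$ and the tail index set $\Gamma_1$.
\end{proof}

\section{Approximate solutions}\label{approx}

We fix $y_1,\dots,y_N\in\R$ and define
\[
p_{ij}(t)=Q_i((c_j-c_i)t),\qquad p_j=\sum_{i\neq j}p_{ij}.
\]
An {\it ansatz} is a function of the form
\begin{equation}\label{ansatz}
V=\sum_jR_j+W,\qquad R_j=Q_{c_j+a_j(t)}(x-c_jt-y_j-b_j(t)),
\end{equation}
where $W\in\cP(2,2,1)$, the functions $b_j(t)$ have the index set $\Gamma_0$, and $a_j=\dot b_j-2p_j$ for large $t$. Thus $a_j$ has the index set $\Gamma_1$. For bounded $t$ we cut off $a_j$, so that $c_j+a_j>0$. By Taylor's formula $R_j\in\cP(\Gamma_*,\Gamma_1,\Gamma_1)$. Along the other rays $\partial_x^kR_j$ has the inner index set $\Gamma_{k+1}$.

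Let $E(V)=\partial_tV-\partial_x(D^\al V-V^2)$, $R=\sum_jR_j$ and $B_j=R-R_j$. For large $t$,
\begin{equation}\label{E}
\begin{split}
E(V)&=E_0+\partial_tW-\partial_x(D^\al W-2RW-W^2),\\
E_0&=\sum_j\big[\dot a_j\Lambda R_j+2(B_j-p_j)\partial_xR_j\big].
\end{split}
\end{equation}
Along the $j$-th ray $B_j-p_j$ has the inner index set $\Gamma_2$. Using Lemma \ref{calc} (b), it follows that $E(V)\in\cP(2,3,1)$ for every ansatz.

Let $\kappa_0<\kappa_1<\dots$ be the elements of $\Gamma_2$, and let $\Sigma_n=\{\kappa_n,\kappa_{n+1},\dots\}$.

\begin{proposition}\label{constr}
For every $n\geq0$ there is an ansatz $V_n$ such that
\[
E(V_n)\in\cP(\Sigma_n,\Sigma_n+1,\Gamma_1).
\]
The difference $b_j^{(n+1)}-b_j^{(n)}$ is $t^{2-\kappa_n}$ times a polynomial in $\log t$.
\end{proposition}

\begin{proof}
We start from $b=0$, $W=0$. Assume $V=V_n$ is given, and write $\kappa=\kappa_n$, $\Sigma=\Sigma_n$. Notice that $\Sigma+\al$ and $\kappa+\Gamma_0$ are contained in $\Sigma_{n+1}$. If $f$ has the inner index set $\Sigma$, we define its leading coefficients $f_j$, polynomial in $\log t$, by
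\[
f(t,c_jt+y_j+y)=t^{-\kappa}\big(f_j(\log t,y)+o(1)\big).
\]
Let $Q_j^*=Q_j(x-c_jt-y_j)$. The coefficient of $t^{-\kappa}$ in $\la E(V),Q_j^*\ra$ is the polynomial $o_j=\la E(V)_j,Q_j\ra$.

{\bf Step 1: correction of the trajectories.} We replace $b_j$ by $b_j+e_j$, where $e_j$ is $t^{2-\kappa}$ times a polynomial in $\log t$. Regard \eqref{E} as a function of the parameters $(a,b,\dot a)$. Its derivative with respect to $b_j$ lies in $\cP(2,3,1)$, and its derivative with respect to $a_j$ lies in $\cP(1,2,1)$. Therefore $E(V)$ changes by $\sum_j\ddot e_j\Lambda R_j$ plus an element of $\cP(\kappa+\Gamma_0,\kappa+\Gamma_1,\Gamma_1)$. It stays in $\cP(\Sigma,\Sigma+1,\Gamma_1)$, and $o_j$ changes by $\frac12M_j't^\kappa\ddot e_j$. Since $M_j'\neq0$ and $\kappa>2$, we can choose $e_j$ so that $o_j=0$ for all $j$.

{\bf Step 2: correction away from the solitons.} Adding a function $w$ to $W$ changes $E(V)$ by
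\begin{equation}\label{incr}
\partial_tw-\partial_x(D^\al w-2Vw-w^2).
\end{equation}
Assume $w\in\cP(\Sigma,\Sigma,\Gamma_1)$. Since $L_jQ_j'=0$, the pairing of \eqref{incr} with $Q_j^*$ equals
\[
\frac d{dt}\la w,Q_j^*\ra-\big\la w,(2V-2Q_j^*+w)\partial_xQ_j^*\big\ra=O(t^{-\kappa-1/2}).
\]
Thus the $o_j$ do not change. We take $w=IE(V)$, which is allowed by Lemma \ref{calc} (a). The new error is $-\partial_xG$, where
\[
G=D^\al w-2Vw-w^2\in\cP(\Sigma,\Sigma+\al,\Gamma_1)
\]
by Lemma \ref{calc} (b). The coefficients of $G_j$ belong to $\cS(\Xi)$ with $\Xi=\Sigma+\al-\kappa$, and $o_j=0$ means that $\la G_j,Q_j'\ra=0$.

{\bf Step 3: correction near the solitons.} The set $\Xi$ satisfies the hypotheses of Lemma \ref{oneD}. We solve $L_jv_j=-G_j$, coefficient by coefficient, and add to $W$ the function
\[
\widetilde w=t^{-\kappa}\sum_j\chi_j\,v_j(\log t,x-c_jt-y_j)\in\cP(\Sigma,\Sigma+\al,\Gamma_1).
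\]
By \eqref{incr} and Lemma \ref{calc} (b), the new error lies in $\cP(\Sigma,\Sigma+\al+1,\Gamma_1)$. The cutoff and the other summands act at distance $\gtrsim t$ from the $j$-th ray, so the leading coefficient of $D^\al\widetilde w$ is $D^\al v_j$. Hence the leading coefficient of the error is $-\partial_y(G_j+L_jv_j)=0$. The error therefore lies in $\cP(\Sigma_{n+1},\Sigma_{n+1}+1,\Gamma_1)$.
\end{proof}

\section{Energy estimates}\label{energy}

In this section $\|\cdot\|$ is the norm of $H^{\al/2}$, which embeds in $L^\infty$. We fix $\nu\in(2,1+\al)$. We consider functions $V\in C([1,\infty):H^5)\cap C^1([1,\infty):H^2)$ of the form
\begin{equation}\label{hyp}
V=\sum_jQ_j(x-X_j(t))+Z,\qquad|\dot X_j-c_j|+\|Z\|_{H^2}+\|\partial_tZ\|_{H^1}\lesssim t^{-\nu}.
\end{equation}
Every ansatz has this form, with $X_j=c_jt+y_j+b_j$. For $\beta\in\R^N$ let $U(\beta)=\sum_jQ_j(x-X_j-\beta_j)+Z$.

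\begin{lemma}\label{stab}
Assume \eqref{hyp}. There are $\delta,T_0,C>0$ with the following property. Let $u\in C([t_0,t_1]:H^{\al/2})$ be a solution, $t_0\geq T_0$. Assume that for each $t$ there is $\beta^0\in\R^N$ with $|\beta^0|\leq\delta t$ and $\|u-U(\beta^0)\|\leq\delta$. Then $u=U(\beta(t))+\ep$, where $\beta$ is of class $C^1$, $|\beta-\beta^0|+\|\ep\|\leq C\|u-U(\beta^0)\|$, and
\begin{equation}\label{stabest}
|\dot\beta(t)|\leq C(\|\ep(t)\|+g(t)),\qquad\|\ep(t)\|\leq C\|\ep(t_1)\|+C\int_t^{t_1}g\,ds .
\end{equation}
Here $g=t^{-\nu}\min(1,|\beta|)+\|E(V)\|_{H^1}$.
\end{lemma}

\begin{proof}
Let $Y_j=Q_j(x-X_j-\beta_j)$ and $Y_j'=\partial_xY_j$. We determine $\beta$ by the implicit function theorem, from the conditions $\la\ep,Y_j'\ra=0$. By continuity of the flow in $H^{\al/2}$ we may assume that $u$ is smooth. With $U=U(\beta(t))$,
\[
\partial_t\ep=\partial_xw+\sum_j\dot\beta_jY_j'+f,\qquad w=D^\al\ep-n,\qquad n=2U\ep+\ep^2 .
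\]
Apart from $-E(V)$, the term $f$ consists of the changes produced by the translation $\beta$ in $(\dot X_j-c_j)Y_j'$, $\partial_x(ZY_j)$ and $\partial_x(Y_iY_j)$, $i\neq j$. Thus $\|f\|_{H^1}\lesssim g$. Differentiating the orthogonality conditions gives the bound for $\dot\beta$.

Let $\mu$ be a smooth, positive, nonincreasing function of $x/t$, equal to $1/c_j$ for $|x/t-c_j|\leq\delta_0$ and constant on each side of $[c_1,c_N]$. Then $\mu_t\geq c_1|\mu_x|$. For a weight $h$ let
\[
\mathcal M_h=\frac12\int h\ep^2,\qquad\mathcal E_h=\int h\Big(\frac12\ep D^\al\ep-U\ep^2-\frac13\ep^3\Big).
\]
Let $\mathcal D=\int|\mu_x|(\ep^2+|D^{\al/2}\ep|^2)$ and $\mathcal O=(t^{-3/2}\|\ep\|+g)\|\ep\|$. Assume $h$ is a smooth function of $\mu$, with value $h_j$ near the $j$-th ray. We have $\la h\ep,Y_j'\ra=O(t^{-\nu}\|\ep\|)$ by orthogonality. Using \eqref{c1} and \eqref{c3},
\begin{equation}\label{dM}
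\begin{split}
\dot{\mathcal M}_h={}&\frac12\int h_t\ep^2-\frac{1+\al}2\int h_x|D^{\al/2}\ep|^2+\int h_x\Big(U\ep^2+\frac23\ep^3\Big)\\
&-\sum_jh_j\int Y_j'\ep^2+O(\mathcal O).
\end{split}
\end{equation}
Next,
\[
\dot{\mathcal E}_h=\mathcal E_{h_t}-\int hU_t\ep^2+\big\la hw+\tfrac12[D^\al,h]\ep,\partial_t\ep\big\ra .
\]
Here $U_t=-\sum_j(c_j+\dot\beta_j)Y_j'+O(t^{-\nu})$. The terms $\dot\beta_j\int hY_j'\ep^2$ cancel. The terms containing $\dot\beta_j$ which are linear in $\ep$ are $O(\mathcal O)$, because $(D^\al-2Y_j)Y_j'=-c_jY_j'$ is orthogonal to $\ep$. Using \eqref{c4} for the contribution of $\partial_xw$,
\begin{equation}\label{dE}
\dot{\mathcal E}_h=\mathcal E_{h_t}-\frac12\int h_xw(w+\al D^\al\ep)+\sum_jc_jh_j\int Y_j'\ep^2+O(\mathcal O).
\end{equation}

Let $\mathcal F=\mathcal M_\mu+\mathcal E_{\mu^2}$. The sums over $j$ in \eqref{dM} and \eqref{dE} cancel. We have
\[
w(w+\al D^\al\ep)=(1+\al)w^2+\al wn\geq-n^2,
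\]
and $|U|+|\ep|$ is small on the support of $\mu_x$. Using \eqref{c1} for $\mathcal E_{h_t}$, we conclude that
\begin{equation}\label{dF}
\dot{\mathcal F}\geq C^{-1}\mathcal D-C\mathcal O .
\end{equation}
Now choose $h$ with $h_i=\delta_{ij}$. Since
\[
\frac d{dt}\la\ep,Y_j\ra=\int Y_j'\ep^2+O(t^{-\nu}\|\ep\|+g),
\]
it follows from \eqref{dM} that
\begin{equation}\label{dA}
\Big|\frac d{dt}\big(\la\ep,Y_j\ra+\mathcal M_h\big)\Big|\lesssim\mathcal D+t^{-3/2}\|\ep\|+g .
\end{equation}
Finally, take a smooth partition $\sum_{j=0}^N\theta_j^2(x/t)=1$. For $j\geq1$ we let $\theta_j$ equal $1$ near $c_j$ and be supported where $\mu=1/c_j$. Applying \eqref{coer} to $\theta_j\ep$, and using \eqref{c1}, we get
\begin{equation}\label{coerF}
\|\ep\|^2\leq C\mathcal F+C'\sum_j\la\ep,Y_j\ra^2 .
\end{equation}

Let $\lambda=\sup_{[t,t_1]}\|\ep\|\lesssim\delta$ and $G=\|\ep(t_1)\|+\int_t^{t_1}g$. By \eqref{dF}, on $[t,t_1]$,
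\[
\mathcal F\leq C(G\lambda+t^{-1/2}\lambda^2),\qquad\int_t^{t_1}\mathcal D\lesssim G\lambda+\lambda^2 .
\]
By \eqref{dA}, $|\la\ep,Y_j\ra|\lesssim G+\lambda^2+t^{-1/2}\lambda$. Thus \eqref{coerF} gives $\lambda^2\lesssim G\lambda+G^2+(t^{-1/2}+\lambda^2)\lambda^2$. For small $\delta$ and large $T_0$ this implies $\lambda\lesssim G$.
\end{proof}

For higher derivatives a crude estimate is enough.

\begin{lemma}\label{high}
Assume $V$ is an ansatz, $u$ is a smooth solution, $\eta=u-V$ and $m\geq5$. Assume $\|\eta\|_{H^m}\leq1$ on $[t,t_1]$ and $\eta(t_1)=0$. Then, with $\theta=(\al-1)/m$,
\[
\|\eta(t)\|_{H^m}^2\lesssim\|\eta(t)\|_{L^2}^\theta+\int_t^{t_1}\big(\|\eta\|_{L^2}^\theta+\|E(V)\|_{H^m}\big)\,ds .
\]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eta}
\partial_t\eta=\partial_x(D^\al\eta-2V\eta-\eta^2)-E(V).
\end{equation}
Let $f=\partial_x^m\eta$ and $J=(1+D^\al)^{-1}$. The usual energy estimate gives
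\[
\frac d{dt}\|f\|_{L^2}^2=-(4m+2)\int V_xf^2+O\big(\|\eta\|_{H^{m-1}}+\|E(V)\|_{H^m}\big).
\]
The operator $[V,\partial_xD^\al]+(1+\al)V_xD^\al$ has order $\al-1$, and $J\partial_x$ has order $1-\al$. Hence
\[
\frac d{dt}\la Vf,Jf\ra=-(1+\al)\int V_xf^2+O\big(\|\eta\|_{H^{m+1-\al}}+\|E(V)\|_{H^m}\big).
\]
We eliminate $\int V_xf^2$ and integrate in time. The lemma follows, since $|\la Vf,Jf\ra|\lesssim\|\eta\|_{H^{m+1-\al}}\leq\|\eta\|_{L^2}^\theta$.
\end{proof}

\section{The structure of multi-solitons}\label{structure}

We define
\begin{equation}\label{bars}
\bar a_j=-\frac{2c_j}\gamma\sum_{i\neq j}\frac{p_{ij}}{c_j-c_i},\qquad
\bar b_j(t)=-\int_t^{\pm\infty}(\bar a_j+2p_j)\,ds\quad\text{for }\pm t>0 .
\end{equation}

\begin{proposition}\label{struct}
(a) For any $y_1,\dots,y_N$ there is exactly one solution $u$ such that $u-\sum_jQ_j(x-c_jt-y_j)\to0$ in $H^{\al/2}$ as $t\to+\infty$. Every solution which satisfies \eqref{def} in $H^{\al/2}$ as $t\to+\infty$ is of this kind.

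(b) On $\{t\geq1\}$ this solution is an ansatz \eqref{ansatz}.

(c) The function $a_j-\bar a_j$ has the index set $\Gamma_2$, and $b_j-\bar b_j$ has the index set $\Gamma_1$.
\end{proposition}

\begin{proof}
For quantities depending on $n$ we write $A_n=O(t^{-\infty})$ if, for every $K$, we have $A_n=O(t^{-K})$ for all sufficiently large $n$. The constants may depend on $n$. For instance, $\|E(V_n)\|_{H^m}=O(t^{-\infty})$ for every $m$.

{\bf Step 1: existence.} Fix $m\geq5$ and a large $n$, so that $\|E(V_n)\|_{H^m}\lesssim t^{-K}$ with $K$ large. Let $u_T$ be the solution with $u_T(T)=V_n(T)$. Consider an interval $[t_0,T]$, with $t_0$ large, on which $\|u_T-V_n\|_{H^m}\leq\delta$. By \eqref{stabest},
\begin{equation}\label{beta}
|\dot\beta(t)|+\|\ep(t)\|_{H^{\al/2}}\lesssim t^{1-K}+t^{1-\nu}\sup_{[t,T]}|\beta| .
\end{equation}
Since $\nu>2$ and $\beta(T)=0$, this gives $|\beta|+\|u_T-V_n\|_{L^2}\lesssim t^{2-K}$. By Lemma \ref{high}, $\|u_T-V_n\|_{H^m}^2\lesssim t^{1-\theta(K-2)}$. A continuity argument shows that these bounds hold on $[T_0,T]$, with $T_0$ independent of $T$. Along a subsequence $T\to\infty$, the $u_T$ converge locally to a solution in $L^\infty([T_0,\infty):H^m)$ with the same bounds. Solutions in this class are unique, so the limit is an orbit of the flow. By \eqref{eta}, it also satisfies \eqref{hyp}.

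{\bf Step 2: uniqueness.} Let $u$ satisfy \eqref{def} in $H^{\al/2}$. We apply Lemma \ref{stab}, with $V$ a solution from Step 1, and let $t_1\to\infty$. We get $|\dot\beta|\lesssim t^{1-\nu}$, so $\beta$ has a limit. Hence \eqref{def} holds with $x_j=c_jt+y_j$, for some $y_j$. Now let $V$ be any solution from Step 1 with these $y_j$. Then $\beta\to0$, and \eqref{beta} holds with $T=\infty$ and without the term $t^{1-K}$. Therefore $\beta=0$ and $\ep=0$ for large $t$, so $u=V$. This proves (a). It also shows that $u$ is smooth, and that $\eta_n=u-V_n$ is $O(t^{-\infty})$ in every $H^m$.

{\bf Step 3: the tails.} We multiply \eqref{eta} by $e_h=(e^{ihx}-1)/h$, $0<h\leq1$. We have $|e_h|\leq|x|$ and $\|xV_n\|_{W^{1,\infty}}\lesssim t$, and $[e_h,\partial_xD^\al]$ is bounded from $H^2$ to $L^2$ uniformly in $h$. Thus
\[
\Big|\frac d{dt}\|e_h\eta_n\|_{L^2}\Big|\lesssim t\|\eta_n\|_{H^2}+\|\partial_x\eta_n\|_{L^\infty}\|e_h\eta_n\|_{L^2}+\|xE(V_n)\|_{L^2}.
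\]
We integrate from $t=\infty$ and let $h\to0$. This gives $\|x\eta_n\|_{L^2}=O(t^{-\infty})$. By interpolation, $\la x\ra^{1/2}\eta_n=O(t^{-\infty})$ in every $H^m$. Hence $2V_n\eta_n+\eta_n^2=O(t^{-\infty})$ in $\cS^{1,m}(\Gamma_1)$.

In $\cS^{k,m}(\Gamma_1)$ we have $V_n=O(t^{C})$, with $C$ depending only on $k$, and $E(V_n)=O(t^{-\infty})$. We use Duhamel's formula
\[
\eta_n(t)=\int_t^\infty e^{(t-s)\partial_xD^\al}\big[\partial_x(2V_n\eta_n+\eta_n^2)+E(V_n)\big](s)\,ds,
\]
Lemma \ref{oneD} (a) and \eqref{prod}. By induction on $k$, we obtain $\eta_n=O(t^{-\infty})$ in $\cS^{k,m}(\Gamma_1)$ for all $k,m$. By \eqref{eta}, the same holds for the time derivatives.

By Borel's lemma we choose $b_j$, with index set $\Gamma_0$, whose expansion is the formal limit of the $b_j^{(n)}$. We define $R_j$ accordingly. Then
\[
W:=u-\sum_jR_j=W_n+\sum_j(R_j^{(n)}-R_j)+\eta_n .
\]
The last two terms, and their time derivatives, are $O(t^{-\infty})$ in every $\cS^{k,m}(\Gamma_1)$. For given $K$ and large $n$ they are therefore sums of terms \eqref{phg} in each region. Since $W_n\in\cP(2,2,1)$, this proves (b).

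{\bf Step 4: the trajectories.} We pair the identity $E(u)=0$ with $R_j$, and compute modulo functions of $t$ with index set $\Gamma_3$. By Lemma \ref{calc} (a), integrands in $\cP(3,4,1)$ may be dropped. The terms of \eqref{E} containing $W$ contribute
\[
\frac d{dt}\la W,R_j\ra-\big\la W,\dot a_j\Lambda R_j+(2B_j-2p_j+W)\partial_xR_j\big\ra\equiv0 .
\]
Also $(1-\chi_j)E_0R_j\in\cP(3,4,1)$. On the support of $\chi_j$, the terms of $E_0$ with index $i\neq j$ reduce to $2R_j\partial_xR_i$, up to negligible terms. Integrating by parts,
\begin{align*}
0&\equiv\int\chi_j\big[\dot a_jR_j\Lambda R_j+(B_j-p_j)\partial_x(R_j^2)+2R_j^2\partial_xB_j\big]\\
&\equiv\frac12M_j'\dot a_j+M_j\sum_{i\neq j}Q_i'((c_j-c_i)t).
\end{align*}
Since $M_j/M_j'=c_j/\gamma$, this says that $\dot a_j-\dot{\bar a}_j$ has the index set $\Gamma_3$. Part (c) follows by integrating from infinity and using $\dot b_j=a_j+2p_j$.
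\end{proof}

\section{Proof of Proposition \ref{ident}}\label{last}

By Proposition \ref{upgrade}, we may apply Proposition \ref{struct} to both $u(t,x)$ and $u(-t,-x)$. Part (c) of Proposition \ref{ident} follows from uniqueness. For the other parts let $y_j^\pm$ be the asymptotic positions, and define
\[
R^\pm=\sum_jQ_{c_j^\pm}(x-c_j^\pm t-y_j^\pm),\qquad S=\sum_jQ_{c_j^\pm}^2(x-c_j^\pm t-y_j^\pm)\quad\text{for }\pm t>0 .
\]
For integrable $F$ let
\[
\cR F(\xi)=\iint e^{-i(x\xi+t\omega(\xi))}F(t,x)\,dx\,dt .
\]
Since $b_j$ is integrable, $u^2-S\in L^1(\R^2)$. We have $(\partial_t-\partial_xD^\al)(u-R^\pm)=-\partial_x(u^2-S)$ for $\pm t>0$, and $u-R^\pm\to0$ in $L^2$ as $t\to\pm\infty$. Subtracting the two Duhamel formulas for $u(0)$, we obtain the basic identity
\begin{equation}\label{basic}
\widehat{R^-}(0,\xi)-\widehat{R^+}(0,\xi)=i\xi\,\cR[u^2-S](\xi).
\end{equation}

Let $z=|\xi|^\al$. Let $\cN$ be the space of functions which, as $\xi\to0^\pm$, have asymptotic expansions in the monomials $\xi^m$, $m\geq1$, and $|\xi|^\sigma\log^l|\xi|$, $\sigma\in\Gamma_1$. If $g$ is analytic at $0$ and $g(0)\neq0$, then $\cN$ is stable under the substitution $\xi\mapsto\xi g(z)$ (for real $g$). It is stable under multiplication by any analytic function of $z$. An equality $n\al=m+n'\al$ with $m\geq1$ and $n'\geq0$ forces $n\geq q$. Hence, for $g$ analytic at $0$,
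\begin{equation}\label{sep}
g(|\xi|^\al)\in\cN\quad\Longrightarrow\quad g(z)=O(z^q).
\end{equation}
By (F), $\widehat G\in\int G\,dx+\cN$ for $G\in\cS(\Gamma_2)$. In particular
\begin{equation}\label{Qhat}
\widehat{Q_c}=\frac{\widehat{Q_c^2}}{c+z}\in\frac{M(c)}{c+z}+\cN .
\end{equation}
The sources which do not affect our identities form the space
\[
\cZ=\cP(2,3,2)+\partial_x\cP(1,2,2)+\partial_x^2\cP(0,1,2).
\]

\begin{lemma}\label{negl}
Assume the restrictions of $F(t,x)$ and $F(-t,-x)$ to $\{t\geq1\}$ belong to $\cZ$, each for its own family of speeds. Assume that for $|t|\leq1$ the function $F$ is piecewise smooth in $t$ with values in $\cS(\Gamma_2)$. Then $\cR F\in\C+\cN$.
\end{lemma}

\begin{proof}
The strip $|t|\leq1$ is handled by (F), since $e^{-it\omega}\in1+\cN$. By symmetry it remains to consider $\partial_x^{2-k}f$ on $\{t\geq1\}$, where $f\in\cP(k,k+1,2)$ and $k\in\{0,1,2\}$. Let $\mathcal T=\partial_xI$. By Lemma \ref{calc} (a) and induction, $I\mathcal T^nf\in\cP(k,k,k)$, and $\mathcal T^nf$ is integrable on the half-plane. Let $\mathcal Jf=\int_1^\infty e^{-i(t-1)\omega}\widehat f(t,\xi)\,dt$. Integration by parts in $t$ gives $\mathcal Jf=\widehat{If}(1,\xi)-z\,\mathcal J\mathcal Tf$. Thus, for every $K$,
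\[
\mathcal Jf=\sum_{n<K}(-z)^n\,\widehat{I\mathcal T^nf}(1,\xi)+O(z^K).
\]
By (F), each Fourier transform on the right is a smooth function plus a function with index set $\Gamma_{k-1}$. If $k\leq1$, it follows that $\xi^{2-k}\mathcal Jf\in\cN$. If $k=2$, we use in addition that $I\mathcal T^nf$ is an $x$-derivative for $n\geq1$, so its Fourier transform vanishes at $0$. This gives $\mathcal Jf\in\C+\cN$.
\end{proof}

For $\pm t>0$ we define, using the speeds $c_j^\pm$,
\begin{equation}\label{F0}
\begin{split}
F_0={}&\sum_{i\neq j}Q_i(x-c_it)Q_j(x-c_jt)\\
&+\sum_j\big[\bar a_j(t)\Lambda(Q_j^2)-\bar b_j(t)(Q_j^2)'\big](x-c_jt).
\end{split}
\end{equation}
This formula is invariant under $(t,x)\mapsto(-t,-x)$, since $\bar a_j$ is even and $\bar b_j$ is odd.

\begin{lemma}\label{source}
The functions $u^2-S-F_0$ and $\partial_xF_0$ satisfy the hypotheses of Lemma \ref{negl}.
\end{lemma}

\begin{proof}
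The condition on the strip follows from Proposition \ref{struct} (b), applied to $u(t-2,x)$. By symmetry we consider $t\geq1$. Clearly $F_0\in\cP(1,2,2)+\partial_x\cP(0,1,2)$, so $\partial_xF_0\in\cZ$.

Write $u=R+W$ as in \eqref{ansatz}. Then $2RW+W^2\in\cP(2,3,2)$. With $y=x-c_jt$, Taylor's formula gives
\[
R_j^2-Q_j^2(y-y_j)-a_j\Lambda(Q_j^2)(y)+b_j(Q_j^2)'(y)=a_j^2g_0+a_j\partial_xg_1+b_j\partial_x^2g_2,
\]
where $g_0,g_1,g_2\in\cP(\Gamma_*,\Gamma_2,\Gamma_2)$. The right-hand side belongs to $\cZ$. By Proposition \ref{struct} (c), replacing $(a_j,b_j)$ by $(\bar a_j,\bar b_j)$ on the left also costs an element of $\cZ$.

In the products $R_iR_j$, $i\neq j$, we replace one factor at a time. We have $R_j-Q_j(y)=a_jg_3+\partial_xg_4$, where $g_3$ and $g_4$ have the same index sets as $R_j$. Let $\widetilde R$ be $R_i$ or $Q_i(x-c_it)$. Then $a_jg_3\widetilde R\in\cP(2,3,2)$, and
\[
\widetilde R\,\partial_xg_4=\partial_x(\chi_j\widetilde Rg_4)-g_4\,\partial_x(\chi_j\widetilde R)+(1-\chi_j)\widetilde R\,\partial_xg_4 .
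\]
The first term lies in $\partial_x\cP(1,2,2)$ and the other two in $\cP(2,3,2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ident} (a)]
By Lemmas \ref{negl} and \ref{source}, the right-hand side of \eqref{basic} lies in $\C+\cN$. It tends to $0$ as $\xi\to0$, so it lies in $\cN$. By \eqref{Qhat}, the left-hand side equals
\[
\sum_j\frac{M(c_j^-)}{c_j^-+z}-\sum_j\frac{M(c_j^+)}{c_j^++z}
\]
modulo $\cN$. The claim follows from \eqref{sep}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ident} (b)]
Since the speeds agree, we can divide \eqref{basic} by $i\xi$. Using \eqref{Qhat} and the two lemmas,
\begin{equation}\label{shift}
\cR F_0\in\sum_j\frac{M_j(y_j^+-y_j^-)}{c_j+z}+\C+\cN .
\end{equation}
We compute $\cR F_0$ modulo $\cN$. Let $\tau_j=\xi(c_j+z)$. By \eqref{Qhat},
\[
\widehat{Q_i}\Big(\frac{\tau_j}{c_j-c_i}\Big)\equiv M_iP_{ij}(z),\qquad\widehat{p_{ij}}(\tau_j)\equiv\frac{M_iP_{ij}(z)}{|c_i-c_j|}.
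\]
Using $x-c_it$ and $x-c_jt$ as variables of integration,
\begin{align*}
\cR\big[Q_i(x-c_it)Q_j(x-c_jt)\big]&=\frac1{|c_i-c_j|}\widehat{Q_i}\Big(\frac{\tau_j}{c_j-c_i}\Big)\widehat{Q_j}\Big(\frac{\tau_i}{c_i-c_j}\Big)\\
&\equiv\frac{M_iM_jP_{ij}P_{ji}}{|c_i-c_j|}.
\end{align*}
For the remaining terms we use $\cR[g(t)G(x-c_jt)]=\widehat g(\tau_j)\widehat G(\xi)$. The terms with $\bar a_j$ give
\[
M_j'\,\widehat{\bar a_j}(\tau_j)\equiv-\sum_{i\neq j}\frac{M_iM_j}{|c_i-c_j|}\cdot\frac{2P_{ij}}{c_j-c_i}.
\]
Let $v_j=\bar a_j+2p_j$. By \eqref{bars}, the distributional derivative of $\bar b_j$ is $v_j$ minus a point mass $\widehat{v_j}(0)$ at $t=0$. Hence the terms with $\bar b_j$ give
\begin{align*}
-i\xi\,\widehat{Q_j^2}(\xi)\,\widehat{\bar b_j}(\tau_j)&=-\widehat{Q_j^2}(\xi)\,\frac{\widehat{v_j}(\tau_j)-\widehat{v_j}(0)}{c_j+z}\\
&\equiv-\sum_{i\neq j}\frac{M_iM_j}{|c_i-c_j|}\cdot\frac{2(P_{ij}-1/c_i)}{c_j+z}\Big(1-\frac{c_j}{\gamma(c_j-c_i)}\Big).
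\end{align*}
Summing, $\cR F_0\in\Theta(z)+\cN$, with $\Theta$ as in \eqref{Theta}. The identity \eqref{G} now follows from \eqref{shift} and \eqref{sep}, with $\lambda_j=M_j(y_j^+-y_j^-)$ for $j\geq1$. This completes the proof of Proposition \ref{ident}, and with it the proof of Theorem \ref{main}.
\end{proof}

\end{document}
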